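# On Finite Gap Curves with Almost Periodic Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that finite gap curves are nowhere dense among the curves with almost periodic curvature and torsion, as soon as two rationally independent frequencies are allowed. The same holds for the finite gap potentials of the self-focusing nonlinear Schrödinger equation. The obstruction is a Chern class. It also shows that, for an open dense set of almost periodic initial data, this equation has no almost periodic solution that is Hölder continuous in its phases with exponent above $1/3$.

*Mathematics Subject Classification:* 53A04; 37K10; 35Q55; 34D09; 42A75

## 1 Introduction

A unit speed curve $\gamma=\gamma(x)$ in a 3-dimensional space form, with curvature $\kappa$ and torsion $\tau$, can be recovered up to rigid motions from Hasimoto's complex curvature $q=\kappa\exp(i\int\tau)$ [15]. When a curve in $\mathbb R^3$ moves by the vortex filament equation $\gamma_t=\gamma_x\times\gamma_{xx}$, its complex curvature solves, up to a time-dependent phase, the self-focusing nonlinear Schrödinger equation (NLS)
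$$iu_t+u_{xx}+\tfrac12|u|^2u=0.\tag{1.1}$$
This equation is completely integrable (Zakharov and Shabat [26]), and $q$ is the potential of its Lax operator. Potentials that are stationary under some combination of the flows of the NLS hierarchy are called finite gap, as are the corresponding curves.

Periodic potentials can be approximated by finite gap ones. For the Korteweg–de Vries (KdV) equation this goes back to Marchenko and Ostrovskii [23]. For (1.1) and for closed curves in $\mathbb R^3$ it is due to Grinevich [14], and for potentials it holds in all Sobolev norms (Kappeler, Serier and Topalov [17], Djakov and Mityagin [10]). Klein and Kilian [18, 19] proved it for closed curves in all space forms of dimension two and three. They view their theorem as an instance of the general expectation that the finite gap solutions of an integrable system are dense among all solutions.

However, periodicity is exceptional among finite gap potentials. A typical one is quasi-periodic, so the natural space in which to test this expectation is the space of almost periodic functions. For self-adjoint Lax operators, large classes of almost periodic potentials are known to be limits of finite gap potentials (Levitan [21], Sodin and Yuditskii [24]).

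Such approximations underlie the positive results on Deift's question [9], which asks whether almost periodic initial data evolve almost periodically in time. See Binder, Damanik, Goldstein and Lukić [4] for KdV, and Fillman, Li, Lukić and Zhou [12] for the defocusing NLS. Counterexamples were given by Chapouto, Killip and Vişan [5] for KdV, and by Zhang [27], through a Baire category argument, for the defocusing NLS. To our knowledge, no obstruction to finite gap approximation, or to almost periodicity in time, that holds on an open set of almost periodic potentials was known for any of these equations.

Our aim is to show that for (1.1), and hence for curves, the expectation fails on an open dense set. Fix any group $M\subset\mathbb R$ of frequencies of rank at least two. We find an open dense set of potentials with frequencies in $M$, each of which has positive distance from the set of *all* almost periodic finite gap potentials, of any genus and with any frequencies. Finite gap potentials are therefore dense if $M$ has rank at most one, and nowhere dense otherwise (Corollary 7.2).

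The obstruction is not confined to finite genus. No potential in this set is the initial value of a smooth quasi-periodic solution of (1.1). More generally, none is the initial value of an almost periodic solution that is Hölder continuous in its phases with exponent above $1/3$ (Theorem 7.1).

The strategy is as follows. Outside the spectrum, the solutions of the Lax equation that decay at $-\infty$ form an almost periodic family of lines. This family has a Chern class $c(q,\lambda)$, which is stable under perturbations of $q$. It is the continuous counterpart of the winding number of non-Hermitian quasicrystals (Longhi [22], Wang, Wang, You and Zhou [25]). Chern numbers of unstable bundles go back to Alexander, Gardner and Jones [1]. The topology of invariant line bundles of quasi-periodic cocycles has been used for other purposes by Duarte and Klein [11] and by Azimifard [3].

We prove three things about this class.

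- It vanishes for finite gap potentials (Proposition 3.3).
- It is non-zero for a train of solitons whose eigenvalues run around a loop (Proposition 4.2). A very small train of this kind can be placed on an arbitrary background (Proposition 5.3).
- Along an almost periodic solution of (1.1), a non-zero class forces an affine relation between the Lyapunov exponents in space and in time (Proposition 6.5). For a wide loop this relation contradicts the dispersion of (1.1).

The last step evaluates the Atiyah–Bott form [2] by averaging, in the spirit of Krichever [20]. The exponent $1/3$ comes from a cubic remainder, as in the work of Constantin, E and Titi [6] on Onsager's conjecture. The result for curves is Theorem 7.3.

## 2 Extended frames and dichotomies

We use the normalisation of [18] and put
$$\varepsilon=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad \beta^q=\frac12\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad \alpha^q_\lambda=\tfrac12\lambda\varepsilon+\beta^q .$$
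The extended frame solves $F'=F\alpha^q_\lambda$ with $F(0,\lambda)=\mathbb 1$. It is unitary for real $\lambda$, and it yields the curve with complex curvature $q$ by the Sym formula [18, Lemma 2.1]. The columns of $F^{-1}$ solve
$$\psi'=-\alpha\psi\tag{2.1}$$
with $\alpha=\alpha^q_\lambda$. Regauging by $g$ replaces $\alpha$ by $\alpha.g=g^{-1}\alpha g+g^{-1}g'$ and $\psi$ by $g^{-1}\psi$. For a real function $\phi$ we have
$$\alpha^q_\lambda.\exp(\tfrac12\phi\varepsilon)=\alpha^{\exp(-i\phi)q}_{\lambda+\phi'}.\tag{2.2}$$
Since $\beta^q$ is skew-hermitian, the solutions of (2.1) for $\alpha^q_\lambda$ satisfy
$$(\log|\psi|)'=\frac{\operatorname{Im}\lambda}{2}\,\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2}.\tag{2.3}$$

**Almost periodic functions.** For a subgroup $M\subset\mathbb R$ and $0\le k\le\infty$, let $AP^k(M)$ be the closure of the span of the $\mathrm e^{i\omega x}$, $\omega\in M$, under uniform convergence on $\mathbb R$ of the derivatives up to order $k$. We write $AP(M)=AP^0(M)$ and $AP=AP(\mathbb R)$. The rank of $M$ is $\dim_{\mathbb Q}\mathbb QM$. The mean value of $f$ is denoted by $\langle f\rangle$. We also use the Stepanov norm
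$$\|f\|_S=\sup_x\Big(\int_x^{x+1}|f|^2\Big)^{1/2}\le\|f\|_\infty .$$
On potentials it plays the role of the $W^{2,2}$-norm on closed curves.

Throughout, $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. In an expression $f(x\omega)$ with $f$ defined on $\mathbb T^d$, the components of $\omega$ are rationally independent.

**Definition 2.1.** A bounded continuous map $\alpha\colon\mathbb R\to\mathfrak{sl}_2(\mathbb C)$ is *hyperbolic* if (2.1) has an exponential dichotomy. This means that there is an invariant splitting $\mathbb C^2=E^+(x)\oplus E^-(x)$ into lines, with bounded projections, and that there are $C,\mu>0$ with
$$|\psi(x)|\le C\mathrm e^{-\mu|x-x'|}|\psi(x')|$$
for solutions in $E^+$ and $x\le x'$, and for solutions in $E^-$ and $x\ge x'$. We denote by $R(x)$ the involution that equals $\pm1$ on $E^\pm(x)$.

The following facts are standard, see Coppel [7] and Henry [16, Section 7.6].

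**Lemma 2.2.** *Let $\alpha$ be hyperbolic. Every $\tilde\alpha$ with $\|\tilde\alpha-\alpha\|_S$ sufficiently small is hyperbolic, and $\|\tilde R-R\|_\infty\le C'\|\tilde\alpha-\alpha\|_S$. The required smallness, the constant $C'$ and the dichotomy constants of $\tilde\alpha$ depend only on $C$, $\mu$, $\|R\|_\infty$ and $\|\alpha\|_S$. Moreover, $R$ depends holomorphically on $\alpha$, and $\alpha\in AP(M)$ implies $R\in AP(M)$.*

*Proof.* Let $\Phi_n$ be the transfer matrix from $x+n$ to $x+n+1$. Hyperbolicity is equivalent to the invertibility of $(\psi_n)\mapsto(\psi_{n+1}-\Phi_n\psi_n)$ on $\ell^\infty(\mathbb Z,\mathbb C^2)$, and the norm of the inverse and the dichotomy constants control each other [16]. The projection onto $E^-(x)$ is a block of the inverse. The Neumann series therefore gives all claims but the last.

Applying the Lipschitz estimate to translates, we see that $R(\cdot+x_n)$ converges uniformly whenever $\alpha(\cdot+x_n)$ does. This gives the last claim. ∎

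The *spectrum* of $q\in AP$ is the set of $\lambda$ for which $\alpha^q_\lambda$ is not hyperbolic. It contains $\mathbb R$. We write $\rho(q)$ for its complement in the upper half plane. Then $\rho(q)$ contains the half plane $\operatorname{Im}\lambda>\|q\|_\infty$. Indeed, the inverse of $\frac{d}{dx}+\frac12\lambda\varepsilon$ on bounded functions has norm $2/\operatorname{Im}\lambda$ for the maximum norm, so the Neumann series in $\beta^q$ converges.

The *Lyapunov exponent* $L(\lambda)$ is the limit for $x\to\infty$ of the average of $x^{-1}\log|F(x,\lambda)|$ over the hull of $q$. It is subharmonic [8], and (2.3) gives
$$0\le L(\lambda)\le\tfrac12|\operatorname{Im}\lambda|.\tag{2.4}$$
For $\lambda\in\rho(q)$ it is the growth rate of the solutions in $E^+$, that is, the mean of (2.3). There it is positive and, by Lemma 2.2, continuous in $(q,\lambda)$ for the Stepanov norm.

## 3 The Chern class of a potential

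Let $E\colon\mathbb R\to\mathbb{CP}^1\cong S^2\subset\mathbb R^3$ be almost periodic. Choose an $\mathbb R^3$-valued trigonometric polynomial $f(x\omega)$ at uniform distance less than $1$ from $E$. Then $f$ has no zeros on $\mathbb T^d$. Let $n_{jk}=-n_{kj}$ be the degree of $f/|f|$ on the coordinate torus with angles $(\theta_j,\theta_k)$, and put
$$c(E)=\sum_{j<k}n_{jk}\,\omega_j\wedge\omega_k\in\mathbb R\wedge_{\mathbb Q}\mathbb R .\tag{3.1}$$
This element vanishes if and only if all $n_{jk}$ vanish.

**Lemma 3.1.** *The class $c(E)$ is independent of the choices and locally constant in $E$ for the uniform metric. If $E(x)=\mathsf E(x\omega)$ with a continuous map $\mathsf E\colon\mathbb T^d\to\mathbb{CP}^1$, then (3.1) holds with the degrees of $\mathsf E$.*

*Proof.* The group $H^2(\mathbb T^d;\mathbb Z)$ is naturally the second exterior power of the character group of $\mathbb T^d$. This character group is embedded in $\mathbb R$ by $n\mapsto n\cdot\omega$. The element (3.1) is the image of the pull-back of the generator of $H^2(S^2;\mathbb Z)$, so it is unchanged when the group of frequencies is enlarged.

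Two admissible polynomials can thus be written on one torus, and there the linear homotopy between them has no zeros. The same polynomial serves for all maps close to $E$. In the last situation of the lemma, $f/|f|$ is homotopic to $\mathsf E$. ∎

For a hyperbolic $\alpha\in AP$ we put $c(\alpha)=c(E^+)$. For $\lambda\in\rho(q)$ we call $c(q,\lambda)=c(\alpha^q_\lambda)$ the *Chern class* of $q$ at $\lambda$. By Lemmas 2.2 and 3.1, $c(\alpha)$ is locally constant for the Stepanov norm. It is also unchanged under regauging by $g\in AP^1(\mathbb R)$, provided that $g$ can be joined to $\mathbb 1$ by a path of invertible elements of $AP$.

We use the finite gap property in its standard form in terms of polynomial Killing fields [13, Chapter 3].

**Definition 3.2.** Let $\alpha_\lambda=\frac12\lambda\varepsilon+\beta$ with $\beta\colon\mathbb R\to\mathfrak{su}_2$. This family is *finite gap* if there is a polynomial
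$$\xi(x,\lambda)=\varepsilon\lambda^n+\xi_1(x)\lambda^{n-1}+\dots+\xi_n(x)$$
with coefficients in $\mathfrak{sl}_2(\mathbb C)$ such that $\xi'=[\xi,\alpha_\lambda]$. A potential $q$ is finite gap if $\alpha^q_\lambda$ is.

The spectral curve $w^2=-\det\xi(\lambda)$ is allowed to be singular.

**Proposition 3.3.** *Let $\alpha_\lambda$ be almost periodic and finite gap. If $\alpha_{\lambda_0}$ is hyperbolic, then $c(\alpha_{\lambda_0})=0$.*

*Proof.* We have $\xi(x,\lambda)=F^{-1}\xi(0,\lambda)F$. Hence $\det\xi$ is a monic polynomial in $\lambda$ that does not depend on $x$. For real $\lambda$ the frame is unitary, so $\xi(\cdot,\lambda)$ is bounded. By interpolation all $\xi_j$ are bounded.

Let $\alpha_\lambda$ be hyperbolic. The components of $\xi$ in $\operatorname{Hom}(E^\mp,E^\pm)$ grow exponentially for $x\to\pm\infty$ unless they vanish. Therefore $\xi(\cdot,\lambda)=wR$ with a constant $w$ satisfying $w^2=-\det\xi(\lambda)$. In particular $\xi(\cdot,\lambda)$ is almost periodic for all $\lambda$ near $\lambda_0$. By interpolation all $\xi_j$ are almost periodic.

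Since $c$ is locally constant, we may assume $\det\xi(\lambda_0)\neq0$. Join $\lambda_0$ to $\infty$ by a path that avoids the zeros of $\det\xi$, and continue $w$ along it. The path may cross the spectrum. The eigenlines $\ker(\xi(\cdot,\lambda)-w)$ form a path of almost periodic maps to $\mathbb{CP}^1$ which is continuous for the uniform metric and starts at $E^+$. For $\lambda\to\infty$ we have $\lambda^{-n}\xi\to\varepsilon$ uniformly in $x$, so this path ends at a constant map. Lemma 3.1 completes the proof. ∎

The Chern class also vanishes for every potential whose Lyapunov exponent vanishes on the spectrum.

**Proposition 3.4.** *If $q\in AP$ and $c(q,\lambda_0)\ne0$, then $L$ is positive at some point of the spectrum of $q$.*

*Proof.* For $\operatorname{Im}\lambda>\|q\|_\infty$, the homotopy $\sigma q$, $0\le\sigma\le1$, shows that $c(q,\lambda)=0$. So the component $\Omega$ of $\rho(q)$ containing $\lambda_0$ lies in a horizontal strip. By (2.4), $L$ is bounded on $\Omega$. The boundary of $\Omega$ belongs to the spectrum. If the subharmonic function $L$ vanished there, the Phragmén–Lindelöf principle would give $L(\lambda_0)\le0$, a contradiction. ∎

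## 4 Asymptotic analysis of soliton trains

Fix a smooth function $\chi$ with values in $[0,1]$ and support in $(-\frac12,\frac12)$ which equals $1$ on $[-\frac14,\frac14]$. For $\ell>0$ and $z=r+iy$ with $y>0$ we put
$$\varphi_z(x)=4y\,\chi(x/\ell)\cos(rx)\operatorname{sech}(yx),\qquad b_z(\lambda)=\frac{\lambda-z}{\lambda-\bar z}.$$
We consider pairs $(z,\lambda)$ with
$$1\le\operatorname{Im}z\le8,\qquad 2\le\operatorname{Im}\lambda\le7,\qquad|\lambda-z|\ge1,\qquad \operatorname{Re}z,\ \operatorname{Re}\lambda\ge r_0.\tag{4.1}$$
For such pairs $|\lambda-\bar z|\le|\lambda-z|+16$, and hence $|b_z(\lambda)|\ge\frac1{17}$.

**Lemma 4.1.** *There exist $\ell\ge100$, $r_0>0$ and $\delta_0>0$ with the following property. Suppose that (4.1) holds and that $Z$ is a matrix function with $\|Z\|_\infty\le\delta_0$. Then the transfer matrix $\Phi$ of (2.1) for $\alpha^{\varphi_z}_\lambda+Z$, from $-\ell/2$ to $\ell/2$, satisfies*
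$$\big|\mathrm e^{i\lambda\ell/2}\Phi-\operatorname{diag}(b_z(\lambda),0)\big|\le\tfrac1{100}.$$

*Proof.* For each equation occurring in the proof we write $N=\mathrm e^{i\lambda\ell/2}\Phi$. By (2.3), transfer matrices of $\alpha^q_\lambda$ normalised in this way have norm at most $1$, for every $q$ and over every interval.

We begin with the soliton $q_z=2y\,\mathrm e^{-irx}\operatorname{sech}(yx)$. By direct differentiation, (2.1) has in this case the solutions
$$\mathrm e^{-i\lambda x/2}\begin{pmatrix}\lambda-r-iy\tanh yx\\ iy\,\mathrm e^{irx}\operatorname{sech}yx\end{pmatrix},\qquad \mathrm e^{i\lambda x/2}\begin{pmatrix}iy\,\mathrm e^{-irx}\operatorname{sech}yx\\ \lambda-r+iy\tanh yx\end{pmatrix}.$$
We evaluate them at $\pm\ell/2$ and use $|N|\le1$. This gives
$$(\lambda-\bar z)Ne_1=(\lambda-z)e_1+O(\mathrm e^{-\ell/2}),\qquad(\lambda-z)Ne_2=\mathrm e^{i\lambda\ell}(\lambda-\bar z)e_2+O(\mathrm e^{-\ell/2}).$$
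Thus $N=\operatorname{diag}(b_z(\lambda),0)+O(\mathrm e^{-\ell/2})$, with an absolute constant.

Multiplying $q_z$ by $\chi(x/\ell)$ changes it by $O(\mathrm e^{-\ell/4})$ in $L^1$. By variation of parameters, $N$ changes by the same order. We fix $\ell\ge100$ so that the total error so far is at most $\frac1{300}$.

Next, $\varphi_z=\chi q_z+\chi\bar q_z$. We regauge by (2.2) with $\phi=-x\operatorname{Re}\lambda$. The coefficient matrices are then bounded by an absolute constant, and the second summand becomes
$$2y\,\chi(x/\ell)\operatorname{sech}(yx)\,\mathrm e^{i(r+\operatorname{Re}\lambda)x}.$$
Its primitive is $O(1/r_0)$. One integration by parts in the variation of parameters formula shows that this summand changes $N$ by $O(1/r_0)$, with a constant depending only on $\ell$. We fix $r_0$ so that this is at most $\frac1{300}$.

Finally, $Z$ changes $N$ by at most $\mathrm e^{\ell\delta_0}-1$. This is at most $\frac1{300}$ for small $\delta_0$. ∎

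From now on $\ell$, $r_0$ and $\delta_0$ are fixed, and $\omega_1=2\pi/\ell$. Let $\omega_2$ be rationally independent of $\omega_1$, and let $z\colon\mathbb T^1\to\mathbb C$ be a closed curve in the upper half plane. The corresponding *soliton train* is the real potential
$$p(x)=\sum_{n\in\mathbb Z}\varphi_{z(n\ell\omega_2)}(x-n\ell).\tag{4.2}$$
We have $p(x)=P(x\omega_1,x\omega_2)$, where $P$ is the continuous function on $\mathbb T^2$ defined by
$$P(x\omega_1,\theta+x\omega_2)=\varphi_{z(\theta)}(x),\qquad|x|\le\ell/2,\quad\theta\in\mathbb T^1.\tag{4.3}$$
The derivatives of $p$ have the same form. Hence $p\in AP^\infty(\mathbb Z\omega_1+\mathbb Z\omega_2)$.

**Proposition 4.2.** *Suppose that $(z(\theta),\lambda)$ satisfies (4.1) for all $\theta$, and that $z$ winds once around $\lambda$. Let $Z\in AP$ be trace-free with $\|Z\|_\infty\le\delta_0$. Then $\alpha^p_\lambda+Z$ is hyperbolic, its growth rate is at least $\frac9{20}\operatorname{Im}\lambda$, and*
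$$c(\alpha^p_\lambda+Z)=\pm\,\omega_1\wedge\omega_2\ne0 .$$

*Proof.* Let $N$ be the normalised transfer matrix across one of the intervals $n\ell+[-\ell/2,\ell/2]$, and let $b$ be the corresponding value of $b_z(\lambda)$. If $|\psi_2|\le|\psi_1|$, then Lemma 4.1 and $\sqrt2/100<1/68$ give
$$|(N\psi)_1-b\psi_1|\le\tfrac1{68}|\psi_1|\le\tfrac14|b\psi_1|,\qquad|(N\psi)_2|\le\tfrac1{68}|\psi_1|.\tag{4.4}$$
So $\Phi$ maps the cone $|\psi_2|\le|\psi_1|$ into the cone $|\psi_2|\le\frac13|\psi_1|$. On the first cone it multiplies $|\psi_1|$ by at least $\frac3{68}\mathrm e^{\ell\operatorname{Im}\lambda/2}>1$. By the cone criterion the equation is hyperbolic, and $E^+$ lies in the cone at the ends of the intervals. The growth rate is at least $\frac12\operatorname{Im}\lambda-\ell^{-1}\log\frac{68}3\ge\frac9{20}\operatorname{Im}\lambda$.

This applies to $\sigma Z$ for all $\sigma\in[0,1]$, so it suffices to compute $c$ for $Z=0$. In that case $E^+$ is a line bundle over $\mathbb T^2$ by Lemma 2.2.

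Cut $\mathbb T^2$ along the circle $\theta_1=\pi$. The resulting cylinder is fibred by the segments in (4.3). On each segment take the solution in $E^+$ whose first component is $1$ at $x=-\ell/2$. This trivialises $E^+$ over the cylinder. The transition function along the cut is the first component of this solution at $x=\ell/2$. By (4.4) it is homotopic, as a map to $\mathbb C\setminus\{0\}$, to $\theta\mapsto b_{z(\theta)}(\lambda)$. This map has winding number $\pm1$, because $\bar z$ stays in the lower half plane. Hence $E^+$ has degree $\pm1$. ∎

## 5 Asymptotic analysis of the background

For large $\lambda$, a given potential can be gauged away to any order. This is the classical formal diagonalisation. We need to know that its coefficients are real.

**Lemma 5.1.** *Let $q$ be a trigonometric polynomial and $n\ge1$. There are a function $\Lambda(\lambda)=\lambda+\sum_{j=1}^{n-1}d_j\lambda^{-j}$ with real $d_j$, and an $\mathrm{SL}_2(\mathbb C)$-valued gauge $g(\cdot,\lambda)\in AP^\infty(\mathbb R)$, such that*
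$$g=\mathbb 1+O(|\lambda|^{-1}),\qquad\alpha^q_\lambda.g=\tfrac12\Lambda(\lambda)\varepsilon+O(|\lambda|^{-n})$$
*for $|\lambda|\to\infty$, uniformly in $x$.*

*Proof.* Suppose that we have reached the form $\frac12\Lambda\varepsilon+\lambda^{-j}(Y+f\varepsilon)+O(|\lambda|^{-j-1})$ with $Y$ off-diagonal. Suppose also that all coefficients of the expansion in $\lambda^{-1}$ are $\mathfrak{su}_2$-valued trigonometric polynomials. This holds for $j=0$ with $f=0$.

Regauging by $\exp(\lambda^{-j-1}\varepsilon Y)$ removes $Y$, because $\frac12[\varepsilon,\varepsilon Y]=-Y$. If $j\ge1$, we then regauge by $\exp(\lambda^{-j}\phi\varepsilon)$, where $\phi$ is a real trigonometric polynomial with $\phi'=\langle f\rangle-f$. This replaces $f$ by its mean, and we put $d_j=2\langle f\rangle$. Both gauges are $\mathbb 1+O(|\lambda|^{-1})$, and both preserve the property of the coefficients. The lemma follows by induction. ∎

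**Definition 5.2.** Let $\mathcal O$ be the set of $q\in AP$ for which $\rho(q)$ contains a rectangle
$$K=\{r_1\le\operatorname{Re}\lambda\le r_2,\ y\le\operatorname{Im}\lambda\le2y\}$$
such that

(a) $c(q,\lambda)\ne0$ on $K$;

(b) $L(\lambda)>\frac38\operatorname{Im}\lambda$ on $K$;

(c) $r_2-r_1>6\langle|q|^2\rangle^{1/2}$.

Only (a) is needed to exclude finite gap potentials. Conditions (b) and (c) will be used for the flow (1.1).

**Proposition 5.3.** *The set $\mathcal O$ is open in $AP$ for the Stepanov norm. Let $M$ have rank at least two, let $q$ be a trigonometric polynomial, and let $k<\infty$. Then there are real functions $\tilde p\in AP^\infty(M)$ of arbitrarily small $C^k$-norm with $q+\tilde p\in\mathcal O$.*

*Proof.* Openness follows from Lemmas 2.2 and 3.1, the continuity of $L$, and the compactness of $K$.

Put $W=6\langle|q|^2\rangle^{1/2}+7$, and let $\nu$ be large. Since $M$ is dense in $\mathbb R$, there is
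$$s\in[\nu^{-k-1},2\nu^{-k-1}]\qquad\text{with}\quad s\omega_1\in M.$$
Choose $\omega_2$ rationally independent of $\omega_1$ with $s\omega_2\in M$. Choose the curve $z$ so that $sz$ runs once around the boundary of
$$[\nu-2,\nu+W+2]+i[s,8s].$$
Let $p$ be the train (4.2), and put $\tilde p(x)=s\,p(sx)$. Then $\tilde p\in AP^\infty(M)$ and $\|\tilde p\|_\infty=O(s)$. Its derivatives up to order $k$ are $O(s\nu^k)=O(1/\nu)$.

We take $K=[\nu,\nu+W]+i[3s,6s]$. Condition (c) holds for $q+\tilde p$ as soon as $\|\tilde p\|_\infty\le1$. For $\lambda\in K$, let $g$ be the gauge of Lemma 5.1 with $n=k+2$. Since $g^{-1}\beta^{\tilde p}g-\beta^{\tilde p}=O(s/\nu)$ and $\nu^{-k-2}\le s/\nu$, we obtain
$$\alpha^{q+\tilde p}_\lambda.g=\alpha^{\tilde p}_{\Lambda(\lambda)}+O(s/\nu).$$
In the variable $sx$ the right-hand side becomes $\alpha^p_{\Lambda(\lambda)/s}+Z$. Here $Z$ is almost periodic and trace-free, with $\|Z\|_\infty=O(1/\nu)$.

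The function $\Lambda$ is real on the real axis, and $\Lambda'=1+O(\nu^{-2})$ near $K$. Hence
$$\operatorname{Re}\Lambda(\lambda)=\operatorname{Re}\lambda+O(1/\nu),\qquad\operatorname{Im}\Lambda(\lambda)=(1+O(\nu^{-2}))\operatorname{Im}\lambda .$$
For large $\nu$, the point $\Lambda(\lambda)/s$ thus satisfies the hypotheses of Proposition 4.2 for every $\lambda\in K$. The gauge $g$ is close to $\mathbb 1$, so it does not affect hyperbolicity, the growth rate or the Chern class. Therefore $K\subset\rho(q+\tilde p)$, condition (a) holds, and $L(\lambda)\ge\frac9{20}\operatorname{Im}\Lambda(\lambda)>\frac38\operatorname{Im}\lambda$. ∎

## 6 Variations of almost periodic solutions

**Definition 6.1.** A classical solution $u$ of (1.1) on $\mathbb R^2$ is a *regular almost periodic solution* if $(u,u_x)$ is almost periodic on $\mathbb R^2$ and has the form $f(x\omega,t)$, where $f(\cdot,t)$ is continuous on a torus $\mathbb T^d$, $d\le\infty$, and
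$$\sup_{\theta,t}|f(\theta+he_j,t)-f(\theta,t)|=o(|h|^{1/3})\qquad(h\to0)\tag{6.1}$$
for each angle $\theta_j$.

Condition (6.1) holds if $f$ is Hölder continuous in each angle with exponent above $1/3$, uniformly in $t$. In particular, every quasi-periodic solution given by a $C^2$-function on a torus is regular.

With $\beta=\beta^u$ and $\alpha=\alpha^u_\lambda$, equation (1.1) is the flatness condition $dA+A\wedge A=0$ for
$$A=\alpha\,dx+\big(\lambda\alpha+\varepsilon(\beta_x+\beta^2)\big)\,dt .\tag{6.2}$$

We first consider general flat connections. A *split connection* $(A,R)$ consists of:

- an almost periodic $\mathfrak{sl}_2(\mathbb C)$-valued 1-form $A=F^{-1}dF$ on $\mathbb R^2$, with $F\in C^1$;
- an almost periodic trace-free involution $R$ with $d_AR:=dR+[A,R]=0$.

Let $\psi\neq0$ satisfy $d\psi=-A\psi$ and $R\psi=\psi$. Then $d\log|\psi|$ is almost periodic, and we write its mean as
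$$\mathcal L(A)=L\,dx+\hat L\,dt .$$

Exterior derivatives are taken in the sense of distributions. By Stokes' theorem on large rectangles, $\langle d\eta\rangle=0$ whenever $\eta$ and $d\eta$ are almost periodic. For the same reason, the mean along the $x$-direction of a closed almost periodic 1-form does not depend on $t$. For closed almost periodic 1-forms we also have
$$\langle\eta\wedge\zeta\rangle=\langle\eta\rangle\wedge\langle\zeta\rangle .\tag{6.3}$$
Indeed, the Fourier coefficient of a closed form at a frequency $k\ne0$ is a multiple of the covector $k$. So only $k=0$ contributes to Parseval's identity.

**Lemma 6.2.** *Let $(A,R)$ and $(\tilde A,\tilde R)$ be split connections at small uniform distance $\delta$, and put $D=\tilde A-A$ and $X=\frac12\log(R\tilde R)$. Then $X$ and $dX$ are $O(\delta)$, and*
$$\tilde A=(A+\eta R).\mathrm e^X$$
*with a closed almost periodic 1-form $\eta=\frac12\operatorname{tr}(RD)+O(\delta^2)$. Moreover,*
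$$\mathcal L(\tilde A)-\mathcal L(A)=-\operatorname{Re}\langle\eta\rangle.$$
*The constants depend only on bounds for $A$ and $R$.*

*Proof.* Since $R(R\tilde R)R=(R\tilde R)^{-1}$, the matrix $X$ anticommutes with $R$. With $g=\mathrm e^X$ it follows that $g^{-1}Rg=Rg^2=\tilde R$. From
$$d(R\tilde R)=-[A,R\tilde R]-R[D,\tilde R]=O(\delta)$$
we obtain $dX=O(\delta)$.

The connection $B=\tilde A.g^{-1}$ is flat and satisfies $d_BR=0$. Hence $B-A$ commutes with $R$, that is, $B=A+\eta R$. The flatness of $A$ and $B$ gives $d\eta=0$. We have $\eta R=D-d_AX+O(\delta^2)$ and $\operatorname{tr}(R\,d_AX)=d\operatorname{tr}(RX)=0$. This proves the formula for $\eta$.

Finally,
$$\tilde\psi=\mathrm e^{-\int\eta}\,g^{-1}\psi\tag{6.4}$$
satisfies $d\tilde\psi=-\tilde A\tilde\psi$ and $\tilde R\tilde\psi=\tilde\psi$. This gives the last formula. ∎

Now let $(A,R)$ depend holomorphically on $\lambda\in\Omega$. We denote $\partial_\lambda$ by a dot and put $\zeta=\frac12\operatorname{tr}(R\dot A)$. Differentiating the flatness condition gives $d_A\dot A=0$, so $\zeta$ is closed. Lemma 6.2, applied to two nearby values of $\lambda$, shows that
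$$\mathcal L(\lambda+w)-\mathcal L(\lambda)=-\operatorname{Re}\big(w\langle\zeta\rangle\big)+O(|w|^2).\tag{6.5}$$

**Lemma 6.3.** *Let both split connections in Lemma 6.2 be holomorphic and bounded for $\lambda\in\Omega$, and at distance at most $\delta$ there. Then on compact subsets of $\Omega$*
$$\big\langle\operatorname{tr}\big(D\wedge(\dot A+\tfrac12\dot D)\big)\big\rangle=2\langle\eta\rangle\wedge\big(\langle\zeta\rangle+O(\delta)\big)+O(\delta^3).$$

*Proof.* For $0\le\sigma\le1$ put
$$A_\sigma=(A+\sigma\eta R).\mathrm e^{\sigma X},\qquad R_\sigma=\mathrm e^{-\sigma X}R\,\mathrm e^{\sigma X}.$$
These are split connections, holomorphic in $\lambda$, which join $(A,R)$ to $(\tilde A,\tilde R)$. They satisfy
$$\partial_\sigma A_\sigma=\eta R_\sigma+d_{A_\sigma}X .\tag{6.6}$$
We compute $I=\int_0^1\langle\operatorname{tr}(\partial_\sigma A_\sigma\wedge\dot A_\sigma)\rangle\,d\sigma$ in two ways.

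Since $d_{A_\sigma}\dot A_\sigma=0$, the form $\operatorname{tr}(d_{A_\sigma}X\wedge\dot A_\sigma)=d\operatorname{tr}(X\dot A_\sigma)$ has mean zero. The form $\zeta_\sigma=\frac12\operatorname{tr}(R_\sigma\dot A_\sigma)$ is closed, and it equals $\zeta+O(\delta)$ by Cauchy's inequality. By (6.6) and (6.3),
$$I=2\langle\eta\rangle\wedge\int_0^1\langle\zeta_\sigma\rangle\,d\sigma=2\langle\eta\rangle\wedge\big(\langle\zeta\rangle+O(\delta)\big).$$

On the other hand, (6.6) shows that $\partial_\sigma A_\sigma$ is independent of $\sigma$ up to $O(\delta^2)$. Its integral over $\sigma$ is exactly $D$. Hence $\partial_\sigma A_\sigma=D+O(\delta^2)$, and Cauchy's inequality gives $\dot A_\sigma-\dot A=\sigma\dot D+O(\delta^2)$. Therefore
$$\begin{aligned}I&=\langle\operatorname{tr}(D\wedge\dot A)\rangle+\int_0^1\big\langle\operatorname{tr}\big(\partial_\sigma A_\sigma\wedge(\dot A_\sigma-\dot A)\big)\big\rangle\,d\sigma\\&=\big\langle\operatorname{tr}\big(D\wedge(\dot A+\tfrac12\dot D)\big)\big\rangle+O(\delta^3).\qquad\blacksquare\end{aligned}$$

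We will compare a solution with its translate on the torus. The next lemma shows how the Chern class enters this comparison. We write $(\cdot,\cdot)$ for the hermitian product on $\mathbb C^2$.

**Lemma 6.4.** *Let $\alpha(x)=\mathsf a(x\omega)$ be hyperbolic, with $\mathsf a$ continuous on $\mathbb T^d$, and let $n_{jk}$ be the degrees of $E^+$. Let $\psi$ and $\psi^h$ be non-zero solutions in the lines $E^+$ of $\mathsf a(x\omega)$ and of $\mathsf a(x\omega+he_j)$, respectively. For small $h$ the product $(\psi^h,\psi)$ has no zeros, and*
$$\lim_{x\to\infty}\frac1x\arg(\psi^h(x),\psi(x))=\pm\frac h{2\pi}\sum_kn_{jk}\omega_k .$$

*Proof.* By Lemma 2.2 the two lines are $\mathsf E(x\omega)$ and $\mathsf E(x\omega+he_j)$, with a continuous map $\mathsf E$. This gives the first claim.

Choose a smooth map $\mathsf E_0$ that is uniformly close to $\mathsf E$ and depends on finitely many angles. Let $v$ and $v^h$ be the normalised orthogonal projections of $\psi$ and $\psi^h$ onto $\mathsf E_0(x\omega)$ and $\mathsf E_0(x\omega+he_j)$. The quantity $(v',v)$ does not change when $\psi$ is multiplied by a constant, so by (2.1) it depends only on the point of the torus. Thus
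$$(v',v)=i\varrho(x\omega),\qquad((v^h)',v^h)=i\varrho(x\omega+he_j)$$
with one continuous real function $\varrho$ on $\mathbb T^d$.

Orthogonal projection defines a connection on the line bundle $\mathsf E_0$. Let $i\Theta$ be its curvature. Transport $v(x)$ parallel along the segment from $x\omega$ to $x\omega+he_j$, and write the result as $\mathrm e^{-i\vartheta(x)}v^h(x)$. Then $\vartheta-\arg(\psi^h,\psi)$ is bounded. By the definition of curvature,
$$\vartheta'(x)=\varrho(x\omega+he_j)-\varrho(x\omega)-\int_0^h\Theta_{x\omega+h'e_j}(e_j,\omega)\,dh' .$$
By equidistribution, the first two terms have the same mean. The integral of $\Theta$ over a torus with angles $(\theta_j,\theta_k)$ is $\pm2\pi n_{jk}$, with a universal sign. So the mean of $\Theta(e_j,e_k)$ is $\pm n_{jk}/2\pi$, and the formula follows. ∎

**Proposition 6.5.** *Let $u$ be a regular almost periodic solution with initial value $q$, and let $K\subset\rho(q)$ be a closed rectangle. For $\lambda\in K$, the connection (6.2) is split by the involution of its dichotomy, and its exponent $L$ is the Lyapunov exponent of $q$. If $c(q,\cdot)\neq0$ on $K$, there is $(a,b)\in\mathbb R^2\setminus\{0\}$ such that $a\hat L-bL$ is constant on $K$.*

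*Proof.* Let $\Omega$ be a connected open neighbourhood of $K$ with compact closure in $\rho(q)$, and let $\lambda\in\Omega$.

*The splitting.* Parallel transport in the $t$-direction intertwines the equations (2.1) at different times. Over a bounded time interval it is bounded uniformly in $x$. Hence $\alpha(\cdot,t)$ is hyperbolic for all $t$, and its involution satisfies $d_AR=0$.

The times at which $u(\cdot,t)$ is as close to $q$ as Lemma 2.2 requires are relatively dense. Every other time is at bounded distance from one of these. So the dichotomy constants are uniform in $t\in\mathbb R$ and $\lambda\in\Omega$. Lemma 2.2 now shows that $R$ is almost periodic on $\mathbb R^2$, and bounded and holomorphic in $\lambda$. The exponent $L$ can be computed at $t=0$, because $d\log|\psi|$ is closed.

*The comparison.* Since $c\ne0$ and $\omega$ is rationally independent, there is an index $j$ with $\sum_kn_{jk}\omega_k\ne0$. Define $u^h$ by $(u^h,u^h_x)=f(x\omega+he_j,t)$, and let $(A^h,R^h)$ be the corresponding split connection. It is a uniform limit of translates of $(A,R)$, so
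$$\mathcal L(A^h)=\mathcal L(A),\qquad\langle|u^h|^2\rangle=\langle|u|^2\rangle .\tag{6.7}$$
By (6.1) and Lemma 2.2, its distance from $(A,R)$ is $\delta=o(|h|^{1/3})$.

Let $\eta$ be the form of Lemma 6.2 for this pair. Its mean is holomorphic in $\lambda$, and it has zero real part by (6.7). Therefore
$$\langle\eta\rangle=i(a_h\,dx+b_h\,dt)$$
with real numbers $a_h,b_h$ that do not depend on $\lambda$. By (6.4) and Lemma 6.4, applied at $t=0$,
$$|a_h|=\frac{|h|}{2\pi}\Big|\sum_kn_{jk}\omega_k\Big| .\tag{6.8}$$

Write $\Delta$ for the difference between a quantity for $u^h$ and the same quantity for $u$. From (6.2),
$$\begin{aligned}D&=\Delta\beta\,dx+\big(\lambda\Delta\beta+\varepsilon\Delta\beta_x+\varepsilon\Delta(\beta^2)\big)dt,\\ \dot A+\tfrac12\dot D&=\tfrac12\varepsilon\,dx+\big(\lambda\varepsilon+\beta+\tfrac12\Delta\beta\big)dt .\end{aligned}$$
Since $\beta$ is off-diagonal and $\beta^2=-\frac14|u|^2\mathbb 1$, we find
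$$\operatorname{tr}\big(D\wedge(\dot A+\tfrac12\dot D)\big)=\Delta(\operatorname{tr}\beta^2)\,dx\wedge dt=-\tfrac12\Delta(|u|^2)\,dx\wedge dt .$$
This has mean zero by (6.7). Lemma 6.3 therefore gives, uniformly on $K$,
$$(a_h\,dx+b_h\,dt)\wedge\big(\langle\zeta\rangle+o(1)\big)=o(|h|).$$

Divide by $|(a_h,b_h)|$, which by (6.8) is at least a positive multiple of $|h|$. Along a sequence $h\to0$ the normalised vectors converge to a unit vector $(a,b)$, and $(a\,dx+b\,dt)\wedge\langle\zeta\rangle=0$ on $K$. By (6.5), $(a\,dx+b\,dt)\wedge\mathcal L=(a\hat L-bL)\,dx\wedge dt$ is constant on $K$. ∎

## 7 The closure of the finite gap curves

**Theorem 7.1.** *The set $\mathcal O\subset AP$ has the following properties.*

(i) *It is open for the Stepanov norm, and hence for the uniform norm. If $M$ has rank at least two and $0\le k\le\infty$, then $\mathcal O\cap AP^k(M)$ is dense in $AP^k(M)$. Its real elements are dense among the real elements of $AP^k(M)$.*

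(ii) *No $q\in\mathcal O$ is finite gap. Every $q\in\mathcal O$ has positive Lyapunov exponent at some point of its spectrum.*

(iii) *No $q\in\mathcal O$ is the initial value of a regular almost periodic solution of (1.1).*

*Proof.* Part (i) follows from Proposition 5.3, because trigonometric polynomials are dense. Part (ii) follows from Propositions 3.3 and 3.4.

For (iii), suppose that $u$ is such a solution, and let $K$ be as in Definition 5.2. The form $|u|^2dx-2\operatorname{Im}(\bar uu_x)\,dt$ is closed. Hence
$$\langle|u|\rangle\le\langle|u|^2\rangle^{1/2}=\langle|q|^2\rangle^{1/2}=:m.$$
The hermitian part of the $dt$-component of (6.2) is $2\operatorname{Re}\lambda$ times that of the $dx$-component, plus $i\beta\operatorname{Im}\lambda$. Taking the mean of $d\log|\psi|$, we obtain
$$\big|\hat L(\lambda)-2\operatorname{Re}\lambda\cdot L(\lambda)\big|\le\tfrac12m\operatorname{Im}\lambda .\tag{7.1}$$
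For $r\in[r_1,r_2]$, condition (b) and (2.4) give
$$L(r+2iy)-L(r+iy)>\tfrac34y-\tfrac12y=\tfrac14y .\tag{7.2}$$
In particular $L$ is not constant on $K$, so $a\neq0$ in Proposition 6.5. Thus $\hat L-vL$ is constant on $K$, where $v=b/a$.

We compare the values of this function at $r+2iy$ and $r+iy$. By (7.1) and (7.2),
$$|2r-v|\cdot\tfrac14y\le my+\tfrac12my,\qquad\text{that is,}\qquad|2r-v|\le6m .$$
Taking $r=r_1$ and $r=r_2$ gives $r_2-r_1\le6m$. This contradicts condition (c). ∎

Since $\mathcal O$ is open, it contains arbitrarily small trigonometric polynomials with any two prescribed independent base frequencies. For these initial data, (1.1) has no solution that is almost periodic in time with values in $C^2(\mathbb T^2)$.

**Corollary 7.2.** *Let $0\le k\le\infty$. The finite gap potentials are dense in $AP^k(M)$ if $M$ has rank at most one, and nowhere dense otherwise.*

*Proof.* If the rank is at most one, each trigonometric polynomial in $AP(M)$ has its frequencies in a cyclic subgroup of $M$. Among the self-focusing potentials of a given period, the finite gap ones are dense in every Sobolev norm, see [17] and [10, Theorem 19]. This proves the first claim. The second follows from Theorem 7.1(i) and (ii). ∎

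We finally return to curves. The complex curvature of a curve with almost periodic $\kappa$ and $\tau$ need not be almost periodic, so we work with $\kappa$ and $\tau$ directly. We measure the distance between two curves by $\|\kappa-\tilde\kappa\|_S+\|\tau-\tilde\tau\|_S$.

**Theorem 7.3.** *Let $M$ have rank at least two. Consider the curves in a 3-dimensional space form with $\kappa,\tau\in AP(M)$ and $\inf\kappa>0$, with the topology of uniform convergence of $\kappa$ and $\tau$. An open dense set of these curves has the following property: each of them has positive distance from the set of all finite gap curves with almost periodic curvature and torsion. In particular, the finite gap curves are nowhere dense.*

*The same holds for curves in a 2-dimensional space form with geodesic curvature in $AP(M)$.*

*Proof.* In dimension two the potential is the real function $\kappa$, and Theorem 7.1 applies directly.

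In dimension three, regauging by (2.2) with $\phi=\int\tau$ transforms $\alpha^q_\lambda$ into the almost periodic family
$$\alpha^\kappa_{\lambda+\tau}=\tfrac12\lambda\varepsilon+\big(\tfrac12\tau\varepsilon+\beta^\kappa\big).$$
The gauge commutes with $\varepsilon$, so this family is finite gap if the curve is. Consider the almost periodic pairs $(\kappa,\tau)$ for which $\alpha^\kappa_{\lambda+\tau}$ is hyperbolic with non-zero Chern class for some $\lambda$. They form an open set for the Stepanov norm. By Proposition 3.3 this set contains no finite gap curve.

To prove density, we may assume that $\kappa>0$ and $\tau$ are trigonometric polynomials. Let $\phi$ be a real trigonometric polynomial with $\phi'=\tau-\langle\tau\rangle$. By Theorem 7.1(i) there is $\tilde q\in\mathcal O\cap AP^1(M)$ arbitrarily $C^1$-close to $\kappa\mathrm e^{i\phi}$. We can write $\tilde q=\tilde\kappa\mathrm e^{i\tilde\phi}$ with $\tilde\kappa,\tilde\phi\in AP^1(M)$ that are $C^1$-close to $\kappa,\phi$. Put $\tilde\tau=\langle\tau\rangle+\tilde\phi'$. Then
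$$\alpha^{\tilde q}_\lambda.\exp(\tfrac12\tilde\phi\varepsilon)=\alpha^{\tilde\kappa}_{\lambda-\langle\tau\rangle+\tilde\tau}.$$
The gauge is joined to $\mathbb 1$ by the path $\exp(\frac12\sigma\tilde\phi\varepsilon)$, so it preserves the Chern class. Hence $(\tilde\kappa,\tilde\tau)$ belongs to the open set above. ∎

**Remark 7.4.** We indicate the limits of these results.

- We do not know whether the regularity condition (6.1) can be removed from Theorem 7.1(iii). It is used only to make the cubic remainder in Lemma 6.3 smaller than (6.8).
- The density in Theorem 7.1(i) refers to derivatives along the line. We do not claim density in the $C^k$-norms of a fixed torus.
- For KdV and the defocusing NLS, the line $E^+$ stays in a closed hemisphere of $\mathbb{CP}^1$, so the Chern class always vanishes. The approximation problem for these self-adjoint equations is not decided here.
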